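\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Pc}{\mathcal P}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Match}{Match}
\DeclareMathOperator{\NC}{NC}
\DeclareMathOperator{\xing}{cr}

\begin{document}

\title[Semialgebraic regularity theorem]{Semialgebraic regularity theorem for totally nonnegative flag varieties, Ising models, and electrical networks}
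\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed cell of a totally nonnegative partial flag variety, of finite or symmetrizable Kac--Moody type, is semialgebraically homeomorphic to a ball. This strengthens the regularity theorems of Galashin--Karp--Lam and Bao--He. We prove the same for the spaces of planar Ising models and planar electrical networks. In particular these two spaces are regular CW complexes, as conjectured by Galashin--Pylyavskyy and Galashin--Karp--Lam. The proofs use neither the Poincar\'e conjecture nor shellability.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a split real semisimple group, or more generally a split symmetrizable Kac--Moody group, and let $P$ be a standard parabolic subgroup. Lusztig's totally nonnegative part $(G/P)_{\ge0}$ \cite{Lus} is a union of semialgebraic cells. These cells form a regular CW complex, by Galashin, Karp, and Lam \cite{GKL} in finite type and by Bao and He \cite{BH} in general. The homeomorphisms to balls in those theorems come from the topological Poincar\'e conjecture, and need not respect the semialgebraic structure.

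Call a decomposition into semialgebraic strata \emph{semialgebraically regular} if the closure of each stratum is a finite union of strata, and admits a semialgebraic homeomorphism to a closed ball taking the stratum to the interior. Our first result is the following.

\begin{theorem}\label{thm:flag}
The cell decomposition of $(G/P)_{\ge0}$ is semialgebraically regular. Consequently, every semialgebraic triangulation of a closed cell is a piecewise linear (PL) ball.
\end{theorem}

For example, this applies to the closed positroid cells of Postnikov's totally nonnegative Grassmannian $\Gr_{\ge0}(k,n)$ \cite{Pos}.

Our method also reaches two subspaces of the Grassmannian for which regularity was conjectural even in the topological sense. The first is Lam's compactification $E_n$ of the space of planar electrical networks with $n$ boundary vertices \cite{Lam18}. The second is the totally nonnegative orthogonal Grassmannian $\OG_{\ge0}(n,2n)$ \cite{HW}, which Galashin and Pylyavskyy \cite[Theorem~2.3]{GP} identified with the closure of the space of boundary correlation matrices of planar Ising models. Both are stratified by the perfect matchings of $[2n]:=\{1,\dots,2n\}$.

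\begin{theorem}\label{thm:networks}
The cell decompositions of $\OG_{\ge0}(n,2n)$ and of $E_n$ are semialgebraically regular. In particular, both are regular CW complexes.
\end{theorem}

This proves \cite[Conjecture~9.1]{GP} and its electrical analog, which together form the second item in the list of conjecturally regular spaces in \cite[Section~10]{GKL}.

\begin{corollary}\label{cor:homeo}
There is a semialgebraic homeomorphism $E_n\to\OG_{\ge0}(n,2n)$ sending each stratum onto the stratum labeled by the same matching.
\end{corollary}

This settles the existence part of \cite[Question~9.2]{GP}; see also \cite{Gal}. That question asks for a natural map, whereas ours depends on choices.

\subsection{History and motivation}
Rietsch \cite{Rie99,Rie06} constructed the cells of $(G/P)_{\ge0}$ and found their closure relations. Regularity was conjectured by Postnikov \cite{Pos} for Grassmannians and by Williams \cite{Wil} for $G/P$. The corresponding conjecture of Fomin and Shapiro \cite{FS} for unipotent groups was proved by Hersh \cite{Her}. After \cite{GKL,BH}, He and Xie established regularity for twisted flag varieties \cite{HX1} and for wonderful compactifications \cite{HX2}. The proofs in \cite{GKL,BH,HX1,HX2} all recognize a ball by means of the topological Poincar\'e conjecture, as does Lam's recent proof that the $m=4$ amplituhedron is a ball \cite{Lam26}.

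By a theorem of Shiota and Yokoi \cite{SY}, a compact semialgebraic set has a well-defined PL type. This is finer than its topological type. For instance, the cone over the double suspension of the Poincar\'e homology sphere is a polyhedron homeomorphic to a $6$-ball \cite{Can}, but no such homeomorphism is semialgebraic. Theorem~\ref{thm:flag} determines the PL type of each closed cell. It does not follow by rerunning the earlier proofs in the PL category, since that would call for the four-dimensional PL (equivalently, smooth) Poincar\'e conjecture.

The spaces $E_n$ and $\OG_{\ge0}(n,2n)$ are known to be homeomorphic to balls \cite{GKLball,GP}, which is a statement about the closure of the top cell. Hersh and Kenyon \cite{HK} proved that their common face poset is shellable, and hence is the face poset of some regular CW complex. Theorem~\ref{thm:networks} shows that each of the two spaces is that complex.

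\subsection{Open links, retractions, and collapses}
Let $X$ be a cell with closure $Y$. Suppose that $Y$ fails to be a semialgebraic manifold with interior $X$, and consider the transverse link at a generic point of the locus where it fails. This link is a compact manifold with boundary. If its interior is \emph{semialgebraically} homeomorphic to a Euclidean space, then the link is a PL ball, and we reach a contradiction. So we only need to understand the part of the link lying in $X$.

We do this in two situations: when $Y$ locally retracts onto a smaller closed cell (Theorem~\ref{thm:retract}), and when $Y$ is obtained from a ball by collapsing a family of arcs in its boundary (Theorem~\ref{thm:collapse}). The first suffices for $G/P$. For networks we use both, and we need no local product structure along the strata.

\begin{example}
Let $n=3$. The closed cell labeled by $\{14,26,35\}$ is a square. Joining the boundary points $5$ and $6$ maps it onto a segment. The mapping cylinder of this map is a $3$-ball with two triangular and two quadrilateral side faces. Collapsing each triangle along arcs onto an edge yields the closed cell labeled by $\{14,25,36\}$, a ball with three square facets.
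\end{example}

\begin{remark}
Several of our tools have precursors. Induction on links is the method of \cite{GKL}. Proposition~\ref{prop:ball} is a case of Shiota's uniqueness theorem for compactifications \cite[Theorem~1]{Shi}. Theorem~\ref{thm:collapse} is modeled on Cohen's work on PL maps with collapsible fibers \cite{Coh}, which does not apply directly because semialgebraic maps need not be triangulable. In total positivity, collapsing along curves is central to \cite{Her}, and maps with contractible fibers are used in \cite{DHM,BHmatch}. Our proof of Theorem~\ref{thm:flag} relies on the product structure of \cite{BH} for $G/B$, and the retraction we use for $G/P$ is the one studied in \cite[Section~6.2]{GKL}.
\end{remark}

\subsection{Outline}
Section~\ref{sec:overview} states the topological criteria and defines matching towers, which axiomatize the two network spaces. The criteria are proved in Section~\ref{sec:top}. Section~\ref{sec:prelim} collects facts about $G/P$, and Section~\ref{sec:flag} proves Theorem~\ref{thm:flag}. Matching towers are shown to be regular in Section~\ref{sec:towers}, and their axioms are verified for networks in Section~\ref{sec:cases}. Section~\ref{sec:further} poses two problems.

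\section{Overview of the proof}\label{sec:overview}

From now on, apart from the ambient Kac--Moody groups and ind-varieties, \emph{all spaces are semialgebraic and all maps are continuous and semialgebraic}. This applies in particular to homeomorphisms, which we denote by $\cong$. We identify $[0,\infty]$ with $[0,1]$ by $t\mapsto 1/(1+t)$.

\subsection{Manifold pairs}
A \emph{cell} is a space homeomorphic to $\R^m$ for some $m\ge0$. A map $X\to X'$ is \emph{split} if some homeomorphism $X\cong X'\times\R^m$ turns it into the projection. Compositions of split maps are split, and the preimage of a cell under a split map is a cell.

\begin{definition}
A \emph{pair} $(Y,X)$ is a locally compact space $Y$ with an open subset $X$. It is \emph{standard at} $p\in Y$ if some open neighborhood of $p$ is homeomorphic to an open subset of a closed half-space $\R^{d-1}\times\R_{\ge0}$, with the points of $X$ corresponding exactly to the points of the open half-space. (For $d=0$ both half-spaces are a point.) We write $\Sing(Y,X)$ for the closed set of points where the pair is not standard. We call $(Y,X)$ a \emph{manifold pair} if $\Sing(Y,X)=\emptyset$, and a \emph{ball pair} if $(Y,X)\cong([0,1]^d,(0,1)^d)$ for some $d$.
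\end{definition}

\begin{proposition}\label{prop:ball}
If $(Y,X)$ is a manifold pair, $Y$ is compact, and $X$ is a cell, then $(Y,X)$ is a ball pair.
\end{proposition}

\begin{theorem}\label{thm:retract}
Let $(Y,X)$ be a pair with $Y$ compact, let $V\supset X$ be open in $Y$, and let $Z\subset V\setminus X$ be closed in $V$. Suppose that $(Z,Z^\circ)$ is a manifold pair, and that $(r,\nu):V\to Z\times\R_{\ge0}$ is a proper map satisfying the following.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item We have $r|_Z=\mathrm{id}$, $\nu^{-1}(0)=Z$, and $r(X)\subset Z^\circ$.
\item For some $\delta>0$, the map $(r,\nu):X\cap\{\nu<\delta\}\to Z^\circ\times(0,\delta)$ is split.
\end{enumerate}
Then $Z\cap\Sing(Y,X)$ is nowhere dense in $\Sing(Y,X)$.
\end{theorem}

\begin{theorem}\label{thm:collapse}
Let $(K,K^\circ)$ be a ball pair and let $\varphi:K\to Y$ be surjective. Suppose that each fiber meeting $K^\circ$ is a point, and that each fiber is homeomorphic to a collapsible polyhedron (for instance, a point or a closed arc). Then $(Y,\varphi(K^\circ))$ is a ball pair.
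\end{theorem}

\subsection{Matching towers}
Let $\Match_n$ be the set of perfect matchings of $[2n]$, drawn as chords of a circle, and let $\xing(\tau)$ be the number of crossing pairs of chords of $\tau$. Let $1\le j\le 2n-1$. We say that $\tau$ has a \emph{cup} at $j$ if $\{j,j+1\}$ is a chord. Otherwise $\tau$ has a \emph{descent} at $j$ if the chords through $j$ and $j+1$ cross, and an \emph{ascent} if they do not. Let $s_j\tau$ be obtained by exchanging $j$ and $j+1$. If $\tau$ has an ascent at $j$, then $s_j\tau$ has a descent at $j$ and one more crossing, and conversely. For $\sigma\in\Match_{n-1}$, let $\iota_j\sigma\in\Match_n$ be obtained by inserting a cup at $j$.

\begin{definition}\label{def:tower}
Fix $\gamma\in\{0,1\}$ and put $t\oplus t':=t+t'+\gamma tt'$. A \emph{matching tower} consists of compact spaces $\X_n=\bigsqcup_{\tau\in\Match_n}X_\tau$ for $n\ge1$, and maps
\[
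\iota_j:\X_{n-1}\to\X_n,\qquad a_j:[0,\infty)\times\X_n\to\X_n\qquad(n\ge2,\ 1\le j\le 2n-1),
\]
subject to the axioms below. We write $a_j^t:=a_j(t,\cdot)$. We omit the index when it is the largest possible, so that $a=a_{2n-1}$ and $\iota=\iota_{2n-1}$ for maps with target $\X_n$.
\begin{enumerate}[label=(M\arabic*)]
\item $\X_1$ is a point. Some homeomorphism of $\X_n$ permutes the strata according to the cyclic rotation of $[2n]$.
\item $\iota_j$ is injective and $\iota_j(X_\sigma)=X_{\iota_j\sigma}$.
\item We have $a_j^0=\mathrm{id}$, $a_j^ta_j^{t'}=a_j^{t\oplus t'}$, and $a_j^t\iota_j=\iota_j$. If $\tau$ has an ascent at $j$, then $a_j$ restricts to a bijection $(0,\infty)\times X_\tau\to X_{s_j\tau}$.
\item $a$ extends to a map $[0,\infty]\times\X_n\to\X_n$.
\item For $n\ge3$ and $j\le 2n-3$, we have the following equalities of maps to $\X_n$:
\[
a^sa_j^t=a_j^ta^s,\qquad a^s\iota_j=\iota_ja^s,\qquad \iota a_j^t=a_j^t\iota,\qquad \iota\iota_j=\iota_j\iota .
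\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:tower}
In a matching tower, each decomposition $\X_n=\bigsqcup X_\tau$ is semialgebraically regular, and $\dim X_\tau=\xing(\tau)$. The closure order on $\Match_n$ is the same for all matching towers.
\end{theorem}

\begin{theorem}\label{thm:examples}
The sequences $(\OG_{\ge0}(n,2n))_{n\ge1}$ and $(E_n)_{n\ge1}$ are matching towers.
\end{theorem}

\subsection{Plan of the proof}
Theorem~\ref{thm:flag} is deduced from Proposition~\ref{prop:ball} and Theorem~\ref{thm:retract}, first for $G/B$ and then for $G/P$. Theorem~\ref{thm:networks} is the combination of Theorems~\ref{thm:tower} and~\ref{thm:examples}.

These two theorems also give Corollary~\ref{cor:homeo}. Since the closure orders agree, we can build the homeomorphism one closed cell at a time, in order of increasing dimension. Once it is defined on the boundary sphere of a cell, we extend it radially over the ball, and the radial extension is again semialgebraic.

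\section{Topological results}\label{sec:top}

\subsection{Background}
We use three theorems of semialgebraic geometry.
\begin{enumerate}[label=(S\arabic*)]
\item \emph{Triangulation} \cite[Theorems~4.4 and~4.5]{Cos}. Given a compact space, finitely many subsets, and a real-valued map $\rho$, there is a finite triangulation in which the subsets are unions of open simplices and $\rho$ is affine on each simplex.
\item \emph{Hardt triviality} \cite[Theorem~9.3.2]{BCR}. Given a map $f:V\to A$ and a subset $X\subset V$, there is a finite partition of $A$ such that over each part, $f$ is a product projection and $X$ is a subproduct.
\item \emph{Hauptvermutung} \cite{SY}. Two compact polyhedra that are semialgebraically homeomorphic are PL homeomorphic.
\end{enumerate}
Statement (S3) also holds for polyhedra with a base point, as one sees by attaching a simplex of large dimension at the base point. The second sentence of Theorem~\ref{thm:flag} follows from the first by (S3).

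If $Y$ is compact and is triangulated compatibly with $X$, then $(Y,X)$ has the same local structure at all points of an open simplex. Thus $\Sing(Y,X)$ is a subcomplex, and in particular is semialgebraic.

We also use the following facts from PL topology \cite[Chapters~2 and~3]{RS}.
\begin{enumerate}[label=(PL\arabic*)]
\item Links of simplices in a PL manifold are PL spheres or PL balls. The boundary of a compact PL manifold has a PL collar.
\item (Newman.) The complement of a PL $d$-ball in a PL $d$-sphere is the interior of a PL $d$-ball.
\item (Whitehead.) Let $M$ be a PL manifold, possibly with boundary, and let $\rho:M\to[0,\delta)$ be a proper PL function. For small $\varepsilon>0$, the set $N=\{\rho\le\varepsilon\}$ is a regular neighborhood of $\rho^{-1}(0)$. It is a PL manifold with boundary $(N\cap\partial M)\cup\{\rho=\varepsilon\}$. If $\rho^{-1}(0)$ is collapsible, then $N$ is a PL ball.
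\end{enumerate}

\begin{lemma}\label{lem:PL}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If a point $x$ of a compact polyhedron $Q$ has a neighborhood homeomorphic to a closed ball, then it has a neighborhood which is a PL ball.
\item Let $(M,M^\circ)$ be a pair and let $A\subset\R^k$ be open and nonempty. If $(A\times M,A\times M^\circ)$ is a manifold pair, then so is $(M,M^\circ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): Choose a triangulation $h:Q'\to Q$ in which the given neighborhood is a subcomplex. By (S3), this subcomplex is a PL ball. By the pointed form of (S3), there is a PL homeomorphism $Q'\to Q$ sending $h^{-1}(x)$ to $x$, and it carries this ball to the required neighborhood.

(ii): Triangulate a compact neighborhood of $x\in M$ with $x$ as a vertex, and let $L$ be the link of $x$. For $a\in A$, the link of $(a,x)$ in $A\times M$ is the join $S^{k-1}*L$, which is a PL sphere or ball by (i). By (PL1), $L$ is a PL sphere (possibly empty) or ball. So $M$ is a PL manifold near $x$. Its manifold interior is $M^\circ$, because the manifold interior of $A\times M$ is $A\times M^\circ$.
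\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
Let $X\cong\R^d$. Since $X$ is dense in $Y$, we may assume that $d\ge1$. After triangulating, $Y$ is a PL manifold with interior $X$, by Lemma~\ref{lem:PL}(i). Let $Q$ be obtained from $Y$ by attaching a cone over $\partial Y$, with apex $o$. A PL collar gives $Q\setminus\{o\}\cong X\cong\R^d$. This homeomorphism extends to the one-point compactifications, and the extension $Q\to S^d$ is semialgebraic. By (S3), $Q$ is a PL sphere. The attached cone is the star of $o$, so it is a PL ball. By (PL2), $Y$ is a PL ball.
\end{proof}

\subsection{Links}

\begin{lemma}\label{lem:link}
Let $(V,X)$ be a pair, let $A\subset\R^k$ be open and nonempty, and let $(\pi,\rho):V\to A\times[0,\delta)$ be proper. Put $\Sigma:=\rho^{-1}(0)$. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sing(V,X)\subset\Sigma\subset V\setminus X$, and $\pi$ maps $\Sigma$ bijectively onto $A$;
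\item every nonempty open subset of $A$ contains a point $a$ such that $X\cap\{\pi=a,\ \rho=\varepsilon\}$ is a cell for all small $\varepsilon>0$.
\end{enumerate}
Then $\Sing(V,X)\neq\Sigma$.
\end{lemma}

\begin{proof}
Apply (S2) to $(\pi,\rho)$ over $A\times(0,\delta)$. The boundaries of the parts in $A\times(0,\delta)$ have dimension at most $k$, so their closures meet $A\times\{0\}$ in dimension less than $k$. Hence a single part contains $A'\times(0,\delta')$, for some open box $A'\subset A$ and some $\delta'>0$. Let $V'$ be the preimage of $A'\times[0,\delta')$. We obtain a homeomorphism
\[
\theta:A'\times(0,\delta')\times L\to V'\setminus\Sigma
\]
over $A'\times(0,\delta')$, under which $X$ corresponds to $A'\times(0,\delta')\times L^\circ$. Here $L$ is compact, and $L^\circ$ is a cell by (ii). By (i) and Lemma~\ref{lem:PL}(ii), $(L,L^\circ)$ is a manifold pair. By Proposition~\ref{prop:ball}, it is a ball pair.

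Extend $\theta$ by sending $\{a\}\times\{0\}\times L$ to the point of $\Sigma$ over $a$. Since $(\pi,\rho)$ is proper and its fiber over $(a,0)$ is a point, the extension is continuous. It is also proper and surjective onto $V'$. It therefore identifies $V'$ with the product of $A'$ and the open cone over $L$. Viewing $L$ as a hemisphere, we see that this cone is a closed half-space, whose interior is $(0,\delta')\times L^\circ$. So $(V,X)$ is standard at every point of $V'$.
\end{proof}

\subsection{Retractions and collapses}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Put $S:=\Sing(Y,X)$, and suppose that the conclusion fails. Since $Z$ is closed in the open set $V$, there is an open set $V'\subset V$ with $\emptyset\ne S\cap V'\subset Z$.

We first straighten $S$ inside $Z$. If $S\cap V'$ meets $Z^\circ$, we work in a chart of $Z^\circ$. Otherwise we work in a half-space chart of $Z$, where $S\cap V'$ lies in the boundary hyperplane. Near a suitable one of its points $p$, the set $S\cap V'$ is the graph of a map on an open subset $A$ of a coordinate subspace. Subtracting this map from the other coordinates, we identify a neighborhood $O$ of $p$ in $Z\cap V'$ with
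\[
A\times\{h\in H: |h|<\delta'\},\qquad 0<\delta'\le\delta .
\]
Here $H$ is a Euclidean space or a closed half-space, $S\cap O$ is given by $h=0$, and $Z^\circ\cap O$ is given by $h\in\operatorname{int}H$.

For $x\in r^{-1}(O)$, write $r(x)=(a,h)$ and put $\pi(x):=a$ and $\rho(x):=|h|+\nu(x)$. Let $V_1:=\{x\in r^{-1}(O):\rho(x)<\delta'\}$. Then $(\pi,\rho):V_1\to A\times[0,\delta')$ is proper. The fiber of the proper map $(r,\nu)$ over $(p,0)$ is $\{p\}$, so after shrinking $A$ and $\delta'$ we have $V_1\subset V'$. It follows that $S\cap V_1=\rho^{-1}(0)$.

For $a\in A$ and $0<\varepsilon<\delta'$, the set $X\cap\{\pi=a,\ \rho=\varepsilon\}$ is the preimage of the cell
\[
\{((a,h),\,\varepsilon-|h|): h\in\operatorname{int}H,\ |h|<\varepsilon\}\subset Z^\circ\times(0,\delta)
\]
under the split map in (R2). So it is a cell, and Lemma~\ref{lem:link} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
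Put $X:=\varphi(K^\circ)$. Since $K$ is compact and $\varphi^{-1}(X)=K^\circ$, the set $X$ is open and $\varphi:K^\circ\to X$ is a homeomorphism. By Proposition~\ref{prop:ball}, it suffices to show that $S:=\Sing(Y,X)\subset Y\setminus X$ is empty.

Suppose not. Triangulate $(Y,X)$, and let $A$ be a small open box in a simplex of $S$ of maximal dimension. Some open neighborhood $V$ of $A$ in $Y$ is the product of $A$ with the open cone over the link of this simplex. The projection to $A$ and the cone coordinate give a proper map $(\pi,\rho):V\to A\times[0,\delta)$ with $\rho^{-1}(0)=A=S\cap V$. We reach a contradiction by checking condition (ii) of Lemma~\ref{lem:link}.

By (S2), every nonempty open subset of $A$ contains a nonempty open set $A'$ over which $\pi\varphi$ is a product projection, compatibly with $K^\circ$. Fix $a\in A'$, and put
\[
M:=(\pi\varphi)^{-1}(a),\qquad M^\circ:=M\cap K^\circ,\qquad \tilde\rho:=\rho\varphi|_M .
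\]
Since $A'\times M$ is identified with an open subset of $K$, Lemma~\ref{lem:PL}(ii) shows that $(M,M^\circ)$ is a manifold pair, say of dimension $m$. The function $\tilde\rho:M\to[0,\delta)$ is proper. Its zero set $F$ is a fiber of $\varphi$, and lies in $\partial M=M\setminus M^\circ$.

Triangulate $\{\tilde\rho\le\delta/2\}$ so that $\tilde\rho$ is affine on simplices. Then $\{\tilde\rho<\delta/2\}$ is a PL manifold by Lemma~\ref{lem:PL}(i), and $F$ is a collapsible polyhedron by (S3). Let $N:=\{\tilde\rho\le\varepsilon\}$ with $\varepsilon$ small. Applying (PL3) to this manifold and to its boundary, we find that $N$ is a PL $m$-ball and $N\cap\partial M$ is a PL $(m-1)$-ball. Therefore
\[
M^\circ\cap\{\tilde\rho=\varepsilon\}=\partial N\setminus(N\cap\partial M)
\]
is a cell, by (PL2). The map $\varphi$ sends it homeomorphically onto $X\cap\{\pi=a,\ \rho=\varepsilon\}$, as required.
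\end{proof}

\section{\texorpdfstring{$G/P$}{G/P}: preliminaries}\label{sec:prelim}

\subsection{Notation}
We use the pinning conventions of \cite[Section~4]{GKL}. Thus $B=TU$ and $B_-=TU_-$ are opposite Borel subgroups, $W$ is the Weyl group, $y_i(t)\in U_-$ are the negative simple root elements, and $\dot w$ is the standard representative of $w\in W$. In the Kac--Moody case, $G$ is the minimal group of \cite[Section~7.4]{Kum}. The flag varieties are then ind-varieties, but each space to which we apply the results of Section~\ref{sec:overview} lies in a finite-dimensional Schubert variety.

Let $P$ correspond to a set $J$ of simple roots. Let $W^J$ be the set of minimal representatives of $W/W_J$, and let $\pi_J:G/B\to G/P$ be the projection. We have the Levi decomposition $U_-=U_-^{(J)}\rtimes U_J^-$, where $U_J^-=U_-\cap P$. For $z\in W$ and $u\in W^J$, put
\[
\Bc^z:=B\dot zB/B,\quad \Bc_z:=B_-\dot zB/B,\quad \Pc^u:=B\dot uP/P,\quad \Pc_u:=B_-\dot uP/P .
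\]
The map $\pi_J:\Bc^u\to\Pc^u$ is an isomorphism.

\subsection{Affine charts}\label{sec:charts}
For the facts in this subsection, see \cite[Lemma~2.2]{KWY}, \cite[Sections~4 and~8.1]{GKL}, and \cite{BHatlas}.

Let $z\in W$. The group $\Lambda:=\dot zU_-\dot z^{-1}$ acts simply transitively on the open set $C_z:=\dot zB_-B/B$. Put $\Lambda_+:=\Lambda\cap U$ and $\Lambda_-:=\Lambda\cap U_-$. Then $\Lambda=\Lambda_+\Lambda_-=\Lambda_-\Lambda_+$, and the orbits $\Lambda_+\dot zB=\Bc^z$ and $\Lambda_-\dot zB=\Bc_z$ are closed in $C_z$. For $x\in C_z$, let $x_+$ be the unique point of $\Lambda_-x\cap\Bc^z$, and let $x_-$ be the unique point of $\Lambda_+x\cap\Bc_z$. We get a $T$-equivariant isomorphism
\begin{equation}\label{eq:chartB}
C_z\to\Bc^z\times\Bc_z,\qquad x\mapsto(x_+,x_-).
\end{equation}
If $x\in C_z\cap\Bc^{z'}$, then $x_-\in\Bc_z\cap\Bc^{z'}$, and so $z\le z'$.

Similarly, for $u\in W^J$, the group $N:=\dot uU_-^{(J)}\dot u^{-1}$ acts simply transitively on the open set $C_u^J:=\dot uB_-P/P$. Using $N_+:=N\cap U$ and $N_-:=N\cap U_-$ in the same way, we get a $T$-equivariant isomorphism
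\begin{equation}\label{eq:chartP}
C_u^J\to\Pc^u\times\Pc_u,\qquad p\mapsto(p_+,p_-).
\end{equation}
If $z\in uW_J$, then $\pi_J(C_z)=C^J_u$ and $\Lambda=N\rtimes M$, where $M:=\dot zU_J^-\dot z^{-1}$ fixes $\dot uP$.

\subsection{Total positivity}
For $v\le w$, put $R^{>0}_{v,w}:=(G/B)_{\ge0}\cap\Bc_v\cap\Bc^w$. If $w\in W^J$, put $\Pi^{>0}_{v,w}:=\pi_J(R^{>0}_{v,w})\cong R^{>0}_{v,w}$. These are the cells of $(G/P)_{\ge0}=\pi_J((G/B)_{\ge0})$. We denote the closures by $R^{\ge0}_{v,w}$ and $\Pi^{\ge0}_{v,w}$. They are compact, and $\Pi^{\ge0}_{v,w}=\pi_J(R^{\ge0}_{v,w})$.

\begin{theorem}\label{thm:known}
Let $v\le w$ in $W$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(\cite{MR,BHsemi})} Fix a reduced word $(i_1,\dots,i_l)$ for $w$. Put $g_k:=\dot s_{i_k}$ if the $k$th letter belongs to the rightmost reduced subword for $v$, and $g_k:=y_{i_k}(t_k)$ otherwise. Then $(t_k)\mapsto g_1\cdots g_lB$ is a homeomorphism $\R_{>0}^{\ell(w)-\ell(v)}\to R^{>0}_{v,w}$.
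\item \textup{(\cite{Rie06}, \cite[Theorem~B]{BH})} We have $R^{\ge0}_{v,w}=\bigsqcup_{v\le v'\le w'\le w}R^{>0}_{v',w'}$.
\item \textup{(\cite[Theorem~A]{BH})} If $v\le z\le w$, then $R^{>0}_{v,w}\subset C_z$, and \eqref{eq:chartB} restricts to a homeomorphism $R^{>0}_{v,w}\cong R^{>0}_{v,z}\times R^{>0}_{z,w}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:split}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $u\in W^J$, $z\in uW_J$, and $v\le z$. Then $\pi_J$ restricts to a split map $R^{>0}_{v,z}\to\Pi^{>0}_{\bar v,u}$ for some $\bar v\le u$.
\item Let $R:=R^{>0}_{v,w}$, let $\mu$ be a cocharacter of $T$, and let $D$ be a nonempty space. Suppose that $\nu:D\times R\to\R_{>0}$ satisfies $\nu(y,\mu(t)x)=t\nu(y,x)$ for $t>0$. Then the map $D\times R\to D\times\R_{>0}$, $(y,x)\mapsto(y,\nu(y,x))$, is split.
\item Let $\mathcal A$ be an affine variety with a $\mathbb C^*$-action $\mu$ which contracts it to a point $o$ as $t\to0$. Then there is a proper map $\|\cdot\|:\mathcal A\to\R_{\ge0}$, vanishing only at $o$, with $\|\mu(t)x\|=t\|x\|$ for $t>0$.
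\end{enumerate}
\end{lemma}

\begin{proof}
(i): Choose a reduced word for $z$ that begins with one for $u$. The part of the rightmost subword for $v$ lying in the first $\ell(u)$ letters is the rightmost subword for some $\bar v\le u$. The factors $g_k$ with $k>\ell(u)$ lie in $P$. So in the coordinates of Theorem~\ref{thm:known}(i), $\pi_J$ forgets the $t_k$ with $k>\ell(u)$.

(ii): The element $\mu(t)$ multiplies each coordinate $t_k$ by an integer power of $t$. Since $\nu$ is not invariant, one of the exponents is nonzero. Let $R'\subset R$ be the cell where the corresponding coordinate equals $1$. Then
\[
D\times\R_{>0}\times R'\to D\times R,\qquad (y,s,x)\mapsto\bigl(y,\ \mu(s/\nu(y,x))\,x\bigr)
\]
is a homeomorphism under which $\nu$ becomes $s$.

(iii): The coordinate ring of $\mathcal A$ is generated by homogeneous functions $f_i$ of degrees $d_i>0$. Take $\|x\|:=\sum_i|f_i(x)|^{1/d_i}$.
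\end{proof}

\section{Bruhat projections and regularity}\label{sec:flag}

\subsection{The full flag variety}

\begin{proposition}\label{prop:GB}
For all $v\le w$, the pair $(Y,X):=(R^{\ge0}_{v,w},R^{>0}_{v,w})$ is a ball pair.
\end{proposition}

\begin{proof}
We use induction on $\ell(w)-\ell(v)$, the case $v=w$ being trivial. Let $v<z<w$. Taking closures in Theorem~\ref{thm:known}(iii) gives
\[
Y\cap C_z\cong(R^{\ge0}_{v,z}\cap C_z)\times(R^{\ge0}_{z,w}\cap C_z).
\]
A product of manifold pairs is a manifold pair, so $(Y,X)$ is standard on $Y\cap C_z$. By Theorem~\ref{thm:known}, the cell $X$ and these charts cover all of $Y$ except possibly $\dot vB$ and $\dot wB$. Thus $\Sing(Y,X)\subset\{\dot vB,\dot wB\}$.

Now let $z\in\{v,w\}$. Choose a cocharacter $\mu$ contracting $C_z$ to $\dot zB$, and apply Lemma~\ref{lem:split}(iii) to $\mathcal A:=C_z\cap\overline{\Bc^w}$. We use Theorem~\ref{thm:retract} with $V:=Y\cap C_z$, $Z=Z^\circ:=\{\dot zB\}$, and $\nu:=\|\cdot\|$. Condition (R2) holds by Lemma~\ref{lem:split}(ii). A nowhere dense subset of the finite set $\Sing(Y,X)$ is empty, so $\dot zB\notin\Sing(Y,X)$. Proposition~\ref{prop:ball} completes the proof.
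\end{proof}

\subsection{Comparing the two charts}
Let $v\le w$ and $u\in W^J$, and let $z$ be a maximal element of $uW_J\cap[v,w]$. Choose a cocharacter $\lambda$ whose pairing with the simple roots is zero on $J$ and negative off $J$. Put $\mu(t):=\dot u\lambda(t)\dot u^{-1}=\dot z\lambda(t)\dot z^{-1}$. In the notation of Section~\ref{sec:charts}, conjugation by $\mu(t)$ fixes $M$ pointwise, and contracts $N$ to the identity as $t\to0$.

\begin{lemma}\label{lem:compare}
Let $x\in R^{>0}_{v,w}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\pi_J(x)_+=\pi_J(x_+)$.
\item If $t>0$ and $x'\in R^{>0}_{v,w}$ corresponds to $(x_+,\mu(t)x_-)$ under \eqref{eq:chartB}, then $\pi_J(x')_-=\mu(t)\,\pi_J(x)_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=nm\dot zB$ with $n\in N$ and $m\in M$, so that $\pi_J(x)=n\dot uP$. The point $m\dot zB=\lim_{t\to0}\mu(t)x$ lies in $C_z\cap\overline{\Bc^w}$ and projects to $\dot uP$. So it lies in $\Bc^{z'}$ for some $z'\in uW_J$ with $z\le z'\le w$. By maximality $z'=z$, which means that $m\in\Lambda_+\subset U$.

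(i): Factor $n=n_-n_+$ with $n_\pm\in N_\pm$. Then $x_+=n_+m\dot zB$ and $\pi_J(x)_+=n_+\dot uP$, which gives the claim. This also shows that $m$ is determined by $x_+$.

(ii): Factor $m^{-1}nm=b_+b_-$ with $b_\pm\in N_\pm$. Then $x=(mb_+)b_-\dot zB$, so $x_-=b_-\dot zB$. Moreover $\pi_J(x)=(mb_+m^{-1})\cdot m\,\pi_J(x_-)$, and $mb_+m^{-1}\in N\cap U=N_+$. Hence
\[
\pi_J(x)_-=\bigl(m\,\pi_J(x_-)\bigr)_- .
\]
The same formula holds for $x'$, with the same $m$. The claim follows because $\mu(t)$ commutes with $m$ and \eqref{eq:chartP} is $T$-equivariant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flag}}
Let $v\le w$ with $w\in W^J$, and put $(Y,X):=(\Pi^{\ge0}_{v,w},\Pi^{>0}_{v,w})$. By Theorem~\ref{thm:known}(ii) and Lemma~\ref{lem:split}(i), $Y$ is a finite union of cells of $(G/P)_{\ge0}$. We show by induction on $\ell(w)$ that $(Y,X)$ is a ball pair. By Proposition~\ref{prop:ball}, it suffices to show that $S:=\Sing(Y,X)$ is empty.

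The only element of $wW_J$ that is $\le w$ is $w$. So $\pi_J$ identifies the open subset $R^{\ge0}_{v,w}\cap\Bc^w$ of $R^{\ge0}_{v,w}$ with the open subset $Y\cap\Pc^w$ of $Y$. By Proposition~\ref{prop:GB}, $S$ does not meet $\Pc^w$. Thus $S$ is covered by the finitely many nonempty sets $Z:=Y\cap\Pc^u$ with $u\in W^J$ and $u<w$. It is enough to show that each $Z\cap S$ is nowhere dense in $S$.

Fix such a $u$. By Theorem~\ref{thm:known}(ii), $uW_J\cap[v,w]$ is nonempty. Choose $z$ and $\mu$ as for Lemma~\ref{lem:compare}, and put $V:=Y\cap C_u^J$. Then $X\subset V$ by Theorem~\ref{thm:known}(iii), and $Z\subset V\setminus X$ is closed in $C_u^J$. For $p\in V$, the point $p_-$ lies in the $U$-orbit of $p$, and hence in the affine variety $\mathcal A:=\Pc_u\cap\overline{\Pc^w}$, which $\mu$ contracts to $\dot uP$. Using Lemma~\ref{lem:split}(iii), define
\[
r(p):=p_+,\qquad \nu(p):=\|p_-\| .
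\]
Then $r|_Z=\mathrm{id}$ and $\nu^{-1}(0)=Z$.

By Lemmas~\ref{lem:compare}(i) and~\ref{lem:split}(i), the set $Z^\circ:=r(X)$ equals $\pi_J(R^{>0}_{v,z})=\Pi^{>0}_{\bar v,u}$, and this lies in $Z$. Since $X$ is dense in $V$, it follows that $r(V)=Z$ and that $Z^\circ$ is dense in $Z$. Hence $Z=\Pi^{\ge0}_{\bar v,u}\cap C_u^J$, and $(Z,Z^\circ)$ is a manifold pair by induction. The map \eqref{eq:chartP} embeds $V$ as a closed subset of $Z\times\mathcal A$, so $(r,\nu)$ is proper.

Finally, on $X$ the map $(r,\nu)$ factors as
\[
X\cong R^{>0}_{v,z}\times R^{>0}_{z,w}\longrightarrow R^{>0}_{v,z}\times\R_{>0}\longrightarrow Z^\circ\times\R_{>0}.
\]
The first arrow is split by Lemmas~\ref{lem:compare}(ii) and~\ref{lem:split}(ii), and the second by Lemma~\ref{lem:split}(i). So Theorem~\ref{thm:retract} applies, and $Z\cap S$ is nowhere dense in $S$.\qed

\section{From matching towers to regular CW complexes}\label{sec:towers}

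Fix a matching tower.

\subsection{The cap map}
Let $n\ge2$. By (M2), $\iota$ is a homeomorphism from $\X_{n-1}$ onto the union of the strata with a cup at $2n-1$. By (M3), every point $p\in\X_n\setminus\iota(\X_{n-1})$ has a unique expression
\begin{equation}\label{eq:normal}
p=a^{t_0}(q_0),\qquad t_0\in[0,\infty),\quad q_0\text{ in a stratum with an ascent at }2n-1 .
\end{equation}
So the common fixed locus of the maps $a^s$, $s<\infty$, is $\iota(\X_{n-1})$, and these maps preserve its complement. By continuity, $a^sa^\infty=a^\infty$. Therefore
\[
a^\infty=\iota\circ c\qquad\text{for a unique map } c:\X_n\to\X_{n-1}.
\]
Letting $s\to\infty$ in (M5) and cancelling $\iota$, we obtain
\begin{equation}\label{eq:cap}
c\,a_j^t=a_j^t\,c,\qquad c\,\iota_j=\iota_j\,c\qquad(n\ge3,\ j\le2n-3).
\end{equation}

We will also use the following observation. Suppose that a matching has a chord inside an interval $[m]$, and choose such a chord $\{j<l\}$ with $l-j$ minimal. Then the matching has a cup or a descent at $j$. Indeed, if $l>j+1$, then the partner of $j+1$ lies outside $[j,l]$ by minimality.

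\begin{lemma}\label{lem:cap}
Let $n\ge2$ and $\sigma\in\Match_n$. Suppose that $X_\tau$ is a cell of dimension $\xing(\tau)$ for all $\tau\in\Match_m$ with $m<n$, and for all $\tau\in\Match_n$ with $\xing(\tau)\le\xing(\sigma)$. Then $c$ restricts to a split map $X_\sigma\to X_\eta$, for some $\eta\in\Match_{n-1}$ which does not depend on the tower.
\end{lemma}

\begin{proof}
By invariance of domain, the bijections in (M3) among the strata in the hypothesis are homeomorphisms. We use induction on $n$, and then on $\xing(\sigma)$. If $n=2$, then $c$ maps the cell $X_\sigma$ to a point. If $n\ge3$, then $\sigma$ has a chord inside $[2n-2]$, and hence a cup or a descent at some $j\le2n-3$. In the case of a cup, the claim follows by induction from (M2) and \eqref{eq:cap}.

In the case of a descent, induction gives a split map $c:X_{s_j\sigma}\to X_\zeta$. By \eqref{eq:cap}, $c|_{X_\sigma}$ is the composition
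\[
X_\sigma\cong(0,\infty)\times X_{s_j\sigma}\xrightarrow{\ \mathrm{id}\times c\ }(0,\infty)\times X_\zeta\xrightarrow{\ a_j\ }\X_{n-1}.
\]
It remains to see that the last arrow is a split map onto a stratum. If $\zeta$ has a cup at $j$, it is the projection to $X_\zeta$. If $\zeta$ has an ascent at $j$, it is a homeomorphism onto $X_{s_j\zeta}$. If $\zeta$ has a descent at $j$, we write $X_\zeta\cong(0,\infty)\times X_{s_j\zeta}$, and the arrow becomes $(t,t',q)\mapsto(t\oplus t',q)$. This is a split map onto $X_\zeta$, with fiber coordinate $t/(t\oplus t')\in(0,1)$. In every case the target is determined by the matchings alone.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tower}}
We show by induction on $n$, and then on $\xing(\tau)$, that $(\overline{X_\tau},X_\tau)$ is a ball pair of dimension $\xing(\tau)$, and that $\overline{X_\tau}$ is a union of strata whose labels do not depend on the tower. The case $n=1$ is (M1), so let $n\ge2$. If $\tau$ has a cup, we are done by (M2) and induction. Otherwise $\tau$ has a descent, which by (M1) we may assume to be at $2n-1$.

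Put $\sigma:=s_{2n-1}\tau$ and $D:=\overline{X_\sigma}$. By induction, $(D,X_\sigma)$ is a ball pair and $D$ is a union of strata. By Lemma~\ref{lem:cap}, we have a split map $c:X_\sigma\to X_\eta$, and so $c(D)=\overline{X_\eta}$.

\emph{Step 1: the mapping cylinder of $c$ is a ball.} Embed $D$ in a Euclidean space, and put
\[
K:=\{(s,sq,c(q)): s\in[0,1],\ q\in D\},\qquad
K^\circ:=\{(s,sq,c(q)): s\in(0,1),\ q\in X_\sigma\}.
\]
Identify $Z:=K\cap\{s=0\}$ with $\overline{X_\eta}$, and put $Z^\circ:=X_\eta$. Then $(Z,Z^\circ)$ is a manifold pair by induction. Since $K\setminus Z\cong(0,1]\times D$, we have $\Sing(K,K^\circ)\subset Z$. Let $r:K\to Z$ be the last coordinate and let $\nu:=s$. On $K^\circ$, the map $(r,\nu)$ is the split map $c\times\mathrm{id}:X_\sigma\times(0,1)\to X_\eta\times(0,1)$. By Theorem~\ref{thm:retract}, $\Sing(K,K^\circ)$ is nowhere dense in itself, hence empty. By Proposition~\ref{prop:ball}, $(K,K^\circ)$ is a ball pair.

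\emph{Step 2: the cylinder maps onto $\overline{X_\tau}$.} Setting $s=1/(1+t)$ presents $K$ as a quotient of $[0,\infty]\times D$. Since $a^\infty=\iota c$, the map $a$ descends to a map $\varphi:K\to\X_n$. By (M3) we have $\varphi(K^\circ)=X_\tau$, and so $\varphi(K)=\overline{X_\tau}$. This image is the union of $D$, of $\iota(\overline{X_\eta})$, and of the strata $X_{s_{2n-1}\zeta}$ for which $X_\zeta\subset D$ and $\zeta$ has an ascent at $2n-1$. Thus $\overline{X_\tau}$ is a union of strata, with labels independent of the tower.

\emph{Step 3: the fibers of $\varphi$.} Let $p\in\overline{X_\tau}$. Suppose first that $p\in\iota(\X_{n-1})$. For $t<\infty$, the equation $a^t(q)=p$ holds exactly when $q=p$. Also $\varphi|_Z=\iota$ is injective. So $\varphi^{-1}(p)$ is the arc $\{(s,sp,c(p)):s\in[0,1]\}$ if $p\in D$, and is a single point otherwise.

Now suppose that $p\notin\iota(\X_{n-1})$, and write $p=a^{t_0}(q_0)$ as in \eqref{eq:normal}. Inside $K\setminus Z\cong[0,\infty)\times D$, the uniqueness of that expression gives
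\[
\varphi^{-1}(p)=\{(t,a^{t'}(q_0)): t\oplus t'=t_0,\ a^{t'}(q_0)\in D\}.
\]
The points $a^{t'}(q_0)$ with $t'>0$ lie in a single stratum, and $D$ is a closed union of strata. So $t'$ ranges either over all of $[0,t_0]$ or over $\{0\}$, and the fiber is an arc or a point. If $p\in X_\tau$, then the stratum in question is $X_\tau$. It is not contained in $D$, because $\dim X_\tau=\dim D+1$ by (M3). In this case the fiber is a point.

By Theorem~\ref{thm:collapse}, $(\overline{X_\tau},X_\tau)$ is a ball pair, of dimension $\xing(\sigma)+1=\xing(\tau)$.\qed

\section{The Ising and electrical cases}\label{sec:cases}

We now prove Theorem~\ref{thm:examples}. In both cases, the maps $a_j^t$ come from the familiar operations of attaching a boundary spike or a boundary edge to a network \cite{CIM,Lam18,GP}.

\subsection{Positroid cells}
We refer to \cite{Pos} and \cite[Sections~6 and~7]{Lam16} for this material. Let $V\in\Gr_{\ge0}(n,2n)$, and let $x_i$ denote the coordinate functions on $V$, with indices modulo $2n$. The bounded affine permutation of $V$ is
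\[
f_V(i):=\min\{l\ge i: x_i\in\operatorname{span}(x_{i+1},\dots,x_l)\}.
\]
The positroid cells $\Pi_f^{>0}:=\{V:f_V=f\}$ are preserved by positive diagonal matrices. We use two standard facts.

\emph{Bridges.} If $f(j)>f(j+1)$, then adding $b\,x_j$ to $x_{j+1}$, for $b>0$, gives a bijection $\R_{>0}\times\Pi^{>0}_f\to\Pi^{>0}_{fs_j}$. If $f^{-1}(j)>f^{-1}(j+1)$, then adding $b\,x_{j+1}$ to $x_j$ gives a bijection $\R_{>0}\times\Pi^{>0}_f\to\Pi^{>0}_{s_jf}$.

\emph{Duality.} Let $V^\perp$ be the orthogonal complement of $V$ for the form $\sum_i(-1)^ix_ix'_i$. Its Pl\"ucker coordinates are $\Delta_I(V^\perp)=\Delta_{[2n]\setminus I}(V)$, and $f_{V^\perp}(i)=f_V^{-1}(i)+2n$.

\subsection{The orthogonal Grassmannian}
By duality, the space $\OG_{\ge0}(n,2n)$ of \cite{GP} is
\[
\X_n:=\{V\in\Gr_{\ge0}(n,2n):V=V^\perp\}.
\]
For $\tau\in\Match_n$, let $f_\tau(i)$ be the integer in $(i,i+2n)$ congruent modulo $2n$ to the partner of $i$. Then $f_\tau^{-1}(i)=f_\tau(i)-2n$, so $\Pi^{>0}_{f_\tau}$ is stable under $\perp$. By \cite[Section~5]{GP}, $\X_n$ is the disjoint union of the strata $X_\tau:=\X_n\cap\Pi^{>0}_{f_\tau}$.

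Define
\[
\iota_j(V):=\{(x_1,\dots,x_{j-1},s,s,-x_j,\dots,-x_{2n-2}): x\in V,\ s\in\R\}.
\]
Let $a_j^t$ be the linear map of $\R^{2n}$ that multiplies $e_j+e_{j+1}$ by $1+t$, multiplies $e_j-e_{j+1}$ by $(1+t)^{-1}$, and fixes the other basis vectors. Take $\gamma=1$. The identities in (M3) and (M5) are immediate from these formulas.

(M1): $\X_1$ consists of the line spanned by $(1,1)$. The rotation is induced by $x\mapsto(x_2,\dots,x_{2n},(-1)^{n-1}x_1)$.

(M2): The map $\iota_j$ is injective. The nonzero Pl\"ucker coordinates of $\iota_j(V)$ are those of $V$, each taken twice, and $\iota_j(V)$ is isotropic exactly when $V$ is. From the definition of $f_V$ we get $\iota_j(X_\sigma)\subset X_{\iota_j\sigma}$. Conversely, let $V'\in X_{\iota_j\sigma}$. Since $f_{V'}(j)=j+1$ and $V'$ is totally nonnegative, we have $x_j=\kappa x_{j+1}$ on $V'$ for some $\kappa>0$. So $e_j+\kappa e_{j+1}\in V'^\perp=V'$. This vector is isotropic, which forces $\kappa=1$. Hence $V'=\iota_j(V)$ for some subspace $V$, and $V\in X_\sigma$ by the preceding remarks.

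(M3): Let $\tau$ have an ascent at $j$, and put $f:=f_\tau$. Then $f(j)>f(j+1)$ and $f^{-1}(j)>f^{-1}(j+1)$, and none of these four integers is congruent to $j$ or $j+1$. So we may attach the two bridges in succession, with parameters $b,b'>0$, and we arrive at $s_jfs_j=f_{s_j\tau}$. The combined operation on $(x_j,x_{j+1})$ is
\[
\begin{pmatrix}1+bb'&b'\\ b&1\end{pmatrix}=g(\alpha,\beta)\,h,\qquad
g(\alpha,\beta):=\frac1{\sqrt{1-\alpha\beta}}\begin{pmatrix}1&\beta\\ \alpha&1\end{pmatrix},
\]
where $\alpha=b/(1+bb')$, $\beta=b'$, and $h$ is positive diagonal. Absorbing $h$, we obtain a bijection
\[
\{(\alpha,\beta)\in\R_{>0}^2:\alpha\beta<1\}\times\Pi^{>0}_{f_\tau}\to\Pi^{>0}_{f_{s_j\tau}},\qquad(\alpha,\beta,V)\mapsto g(\alpha,\beta)V .
\]
A direct computation gives $(g(\alpha,\beta)V)^\perp=g(\beta,\alpha)V^\perp$. So $g(\alpha,\beta)V\in\X_n$ if and only if $\alpha=\beta$ and $V\in\X_n$. The matrices $g(\alpha,\alpha)$ with $0<\alpha<1$ are exactly the $a_j^t$ with $t>0$. This proves the bijection in (M3). Together with the identities in (M3), it also shows that each $a_j^t$ preserves $\X_n$.

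(M4): The operator $(1+t)^{-1}\bigwedge^na^t$ is a polynomial in $1/(1+t)$, so it extends to $t=\infty$. We must check that the limiting operator does not kill the Pl\"ucker vector of any $V\in\X_n$. For $I\subset[2n-2]$ of size $n-1$, the coordinate of the image indexed by $I\cup\{2n\}$ is
\[
\tfrac12\bigl(\Delta_{I\cup\{2n-1\}}(V)+\Delta_{I\cup\{2n\}}(V)\bigr).
\]
Since $i<f_V(i)<i+2n$ for all $i$, the function $x_{2n-1}$ is nonzero on $V$, and $x_1,\dots,x_{2n-1}$ span $V^*$. So $\Delta_{I\cup\{2n-1\}}(V)>0$ for some such $I$, and the displayed coordinate is positive.

\subsection{Groves}
Let $\Gamma$ be a finite graph with edge set $\mathcal E$, and with a set of boundary vertices that meets every component. A \emph{grove} is a spanning forest in which each component contains a boundary vertex. For weights $w\in\R_{>0}^{\mathcal E}$ and $F\subset\mathcal E$, let $w(F):=\prod_{e\in F}w_e$, and let $\langle F\rangle$ be the partition of the boundary vertices induced by $F$. We regard partitions as basis vectors of a real vector space, and put
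\[
L_\Gamma(w):=\sum_{F\text{ a grove}}w(F)\,\langle F\rangle .
\]
The next lemma makes precise the principle that an edge of weight $0$ may be deleted and an edge of weight $\infty$ may be contracted; compare \cite[Section~4]{Lam18}.

\begin{lemma}\label{lem:cube}
The map $w\mapsto[L_\Gamma(w)]$ to projective space extends to a map on $[0,\infty]^{\mathcal E}$.
\end{lemma}

\begin{proof}
Let $w^m\to w$ with $w^m\in\R_{>0}^{\mathcal E}$ and $w\in[0,\infty]^{\mathcal E}$. It suffices to show that $[L_\Gamma(w^m)]$ converges to a point depending only on $w$. The extension is then continuous, and it is semialgebraic because its graph is the closure of a semialgebraic set.

Write $\mathcal E=\mathcal E_0\sqcup\mathcal E_1\sqcup\mathcal E_\infty$ according to whether $w_e$ is zero, finite and positive, or infinite. For $F\subset\mathcal E$, put $F_i:=F\cap\mathcal E_i$. Let $\bar\Gamma$ be obtained from $\Gamma$ by identifying all boundary vertices. The groves are the edge sets that are acyclic in $\Gamma$ and connect $\bar\Gamma$. Consider two conditions on a grove $F$:
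\begin{enumerate}[label=(\alph*)]
\item $F_\infty$ is a maximal acyclic subset of $\mathcal E_\infty$ in $\Gamma$;
\item $F_0$ is a spanning tree of the contraction $\bar\Gamma/(\mathcal E_1\cup\mathcal E_\infty)$.
\end{enumerate}

Suppose that (a) fails, and choose $e\in\mathcal E_\infty\setminus F$ with $F_\infty+e$ acyclic. Either $F+e$ is a grove, or its unique cycle contains an edge $e'\notin\mathcal E_\infty$, and then $F+e-e'$ is a grove. Suppose that (b) fails. Then some $e\in F_0$ lies on a cycle of $F_0$ in the contraction. Either $F-e$ is a grove, or some $e'\notin\mathcal E_0$ joins its two components in $\bar\Gamma$, and then $F-e+e'$ is a grove. In each case we have found a grove $F'$ with $w^m(F)/w^m(F')\to0$. So the groves that violate (a) or (b) carry a vanishing fraction of the total weight.

The groves satisfying (a) and (b) are exactly the unions $F_0\cup F_1\cup F_\infty$ of independently chosen sets satisfying (a), (b), and
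\begin{enumerate}[label=(\alph*),start=3]
\item $F_1$ is acyclic in $\Gamma/\mathcal E_\infty$, and $F_1\cup\mathcal E_\infty$ has the same components in $\bar\Gamma$ as $\mathcal E_1\cup\mathcal E_\infty$.
\end{enumerate}
Indeed, for such a grove the first half of (c) follows from (a). The second half holds because $F_1\cup F_\infty$ has at most $|F_0|+1$ components in $\bar\Gamma$, while $\mathcal E_1\cup\mathcal E_\infty$ has exactly $|F_0|+1$ by (b). Conversely, any such union $F$ connects $\bar\Gamma$. By (b), no edge of $F_0$ lies on a cycle of $F$ or on a path in $F$ between boundary vertices. So $F$ is acyclic, and $\langle F\rangle=\langle F_1\cup\mathcal E_\infty\rangle$.

The sums over $F_0$ and $F_\infty$ thus contribute only a scalar factor. Therefore $[L_\Gamma(w^m)]$ converges to the class of $\sum_{F_1}w(F_1)\langle F_1\cup\mathcal E_\infty\rangle$, summed over the sets $F_1$ satisfying (c).
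\end{proof}

\subsection{Electrical networks}
We describe $E_n$ in terms of medial graphs. A \emph{diagram} of $\tau\in\Match_n$ is a drawing of its chords as simple curves in a disk, in general position, with any two meeting at most once. Give a positive weight to each of the two smoothings of each crossing; only their ratio will matter. Let $\NC_n\subset\Match_n$ be the set of noncrossing matchings. Sum over all ways to smooth every crossing without creating a closed loop, recording the resulting noncrossing matching with the product of the weights. This gives a point of $\mathbb P(\R^{\NC_n})$.

Color the regions of the diagram black and white in checkerboard fashion, with the boundary arc between $1$ and $2$ white. The white regions and the crossings are the vertices and edges of a graph $\Gamma$, whose boundary vertices are the white regions touching the circle. It is a critical cactus network in the sense of \cite{Lam18}, and the ratios of weights are its conductances $w$. Smoothings without closed loops correspond to groves, and noncrossing matchings correspond to boundary partitions. So the point just defined is $[L_\Gamma(w)]$. In this language, the results that we need from \cite[Section~4]{Lam18} are as follows.

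\begin{theorem}[\cite{Lam18}]\label{thm:Lam}
The compact set $E_n\subset\mathbb P(\R^{\NC_n})$ is a disjoint union of strata $E_\tau$, $\tau\in\Match_n$. For every diagram of $\tau$, the map $w\mapsto[L_\Gamma(w)]$ is a bijection $\R_{>0}^{\xing(\tau)}\to E_\tau$.
\end{theorem}

Take $\X_n:=E_n$, $X_\tau:=E_\tau$, and $\gamma=0$. Rotation and cup insertion act on noncrossing matchings, and we extend them linearly. They also act on weighted diagrams, so Theorem~\ref{thm:Lam} gives (M1) and (M2).

Let $\epsilon_j$ be the Temperley--Lieb operator on $\R^{\NC_n}$ with loop value zero. It kills a matching with a cup at $j$, and otherwise replaces the chords $\{j,k\}$ and $\{j+1,l\}$ by $\{j,j+1\}$ and $\{k,l\}$. Put $a_j^t:=1+t\epsilon_j$. We have $\epsilon_j^2=0$ and $\epsilon_j\iota_j=0$, and operations at disjoint pairs of points commute. This gives the identities in (M3) and (M5).

Applying $a_j^t$ amounts to adding a crossing next to the boundary points $j$ and $j+1$, with smoothings weighted by $1$ and $t$. If $\tau$ has an ascent at $j$, this turns a diagram of $\tau$ into a diagram of $s_j\tau$. So Theorem~\ref{thm:Lam} gives the bijection in (M3). As before, it follows that $a_j^t$ preserves $E_n$.

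It remains to check (M4). Choose a diagram for each $\tau$, and let $Q$ be the disjoint union of the cubes $[0,\infty]^{\xing(\tau)}$. Lemma~\ref{lem:cube} gives a surjective map $\Psi:Q\to E_n$. Adding a crossing next to $2n-1$ and $2n$ adds to $\Gamma$ a boundary spike of conductance $1/t$. Applying Lemma~\ref{lem:cube} to the enlarged graphs gives a map $\Psi':[0,\infty]\times Q\to E_n$. By density, $\Psi'(t,w)=a^t(\Psi(w))$ for all $t<\infty$ and $w\in Q$. By continuity, $\Psi'(\infty,w)$ also depends only on $\Psi(w)$. Since $\mathrm{id}\times\Psi$ is a surjection of compact spaces, $\Psi'$ descends to the required map $[0,\infty]\times E_n\to E_n$.

This completes the proof of Theorem~\ref{thm:examples}, and hence of Theorem~\ref{thm:networks} and Corollary~\ref{cor:homeo}.\qed

\section{Further directions}\label{sec:further}

Our homeomorphisms pass through triangulations and are not given by formulas. In particular, the request for naturality in \cite[Question~9.2]{GP} remains.

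\begin{problem}
Find an explicit stratification-preserving homeomorphism $E_n\to\OG_{\ge0}(n,2n)$ that commutes with rotation.
\end{problem}

The criteria of Section~\ref{sec:overview} do not refer to a group or to a face poset, so they may apply to other spaces that are known to be topological balls.

\begin{problem}
Are the closed cells studied in \cite{HX1,HX2}, and the amplituhedra studied in \cite{Lam26}, semialgebraically homeomorphic to balls?
\end{problem}

\end{document}
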